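\documentclass{amsproc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\cT{{\mathcal T}}
\def\DG{{\rm G}}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\OO}{O}
\DeclareMathOperator{\UU}{U}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\HH}{H}

\title[Two fixed points and Atiyah flops]{Holomorphic $\C^*$-actions with two fixed points and Atiyah flops}
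\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 32M05; Secondary 32J17, 32M25, 57S15, 14M25}

\begin{document}

\begin{abstract}
We show that a circle group of rotations of the six-sphere preserves an integrable complex structure if and only if it is conjugate to a subgroup of $\DG_2$. In particular there are holomorphic $\C^*$-actions on $S^6$ with exactly two fixed points, which answers a question of Jang. The complex structures are obtained from the Alp\"oge--Claude threefold by Atiyah flops. Independently, we construct a compact complex threefold with trivial canonical bundle on which $(\C^*)^2$ acts with two fixed points. It realizes all the eigenvalues allowed in the exceptional case of Kosniowski's theorem on vector fields with two simple zeros.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Background}
If $\C^*$ acts holomorphically on a compact K\"ahler manifold of dimension $n$, with finite and nonempty fixed locus, then it has at least $n+1$ fixed points; this follows from Frankel's work \cite{Fra}. Much less is known without the K\"ahler hypothesis. In 1974 Kosniowski proved that a compact complex manifold carrying a holomorphic vector field with exactly two zeros, both simple, has dimension one or three, \cite{Kos74}. The second value cannot be excluded by fixed point formulas: a general circle subgroup of $\DG_2$ acts on $S^6=\DG_2/\SU(3)$ with two fixed points, and it preserves the octonionic almost complex structure, which is not integrable. Kosniowski's theorem was later extended to symplectic and almost complex circle actions, \cite{PT,Jan17}, and further almost complex examples were given in \cite{Kus}. The existence of a three-dimensional \emph{complex} example remained open. In \cite[Section~2]{Jan20} Jang raises this problem, both in general and for $S^6$, and observes that an example would also produce two of the six types in his classification of actions with four fixed points.

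By a result of Huckleberry, Kebekus and Peternell, the fixed locus of a $\C^*$-action on a complex six-sphere is either a rational curve or a pair of points, \cite[Proposition~2.5]{HKP}. The first complex structure on $S^6$ was constructed in 2026 by Alp\"oge and Claude, see \cite{Alp} and Engel's account \cite{Eng}; other ones can be found in \cite{LR,Via1,Via2}. The Alp\"oge--Claude threefold has a $\C^*$-action, whose fixed locus is a curve. Liang, Liu and Zhang, \cite{LLZ}, have used this threefold and an Atiyah flop to obtain a complex structure on $S^2\times S^4$. We know of no earlier example with two fixed points, on $S^6$ or on any other compact complex threefold.

\subsection{Contents of the paper}
Section \ref{sec:prelim} collects the necessary conditions on the weights at two fixed points. The rest of the paper shows that they are sufficient.

Our local model, studied in Section \ref{sec:Mumford}, is Mumford's toric degeneration of two-dimensional complex tori. It carries an action of $(\C^*)^2$ with two fixed points, and it depends on the choice of a periodic triangulation of the plane. Changing the triangulation amounts to performing Atiyah flops. The flops preserve the number of fixed points, and they transform the weights by the steps of the Euclidean algorithm.

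In Section \ref{sec:elliptic} we compactify this model by means of an explicit family of tori over an elliptic curve. We obtain the following statement (see Theorems \ref{thm:torus} and \ref{thm:twozeros}):

\begin{theorem*}
There exists a compact connected complex threefold with trivial canonical bundle and an effective holomorphic $(\C^*)^2$-action with exactly two fixed points. For all nonzero complex numbers $w_1,w_2,w_3$ with sum zero, it carries a holomorphic vector field with exactly two zeros, whose eigenvalues are
$$\{w_1,w_2,w_3\}\qquad\mbox{and}\qquad\{-w_1,-w_2,-w_3\}.$$
No other eigenvalues occur for a vector field with two simple zeros on a compact complex manifold of dimension greater than one.
\end{theorem*}

The same construction shows that, in dimension three and with $c_1=0$, integrability puts no restriction on the weights, whatever the number of fixed points (Theorem \ref{thm:CY}). The two types of Jang mentioned above are realized in Corollary \ref{cor:four}.

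Sections \ref{sec:linear} and \ref{sec:sphere} are devoted to the six-sphere. We prove that the Atiyah flops in question transform linear circle actions into linear ones, and we apply this to the Alp\"oge--Claude threefold. The outcome is a solution of the Hopf problem with a prescribed rotational symmetry (Theorem \ref{thm:main}):

\begin{theorem*}
For a circle subgroup $G\subset\SO(7)$ the following are equivalent:
\begin{enumerate}
\item $G$ preserves an almost complex structure on $S^6$;
\item $G$ is conjugate to a subgroup of $\DG_2$;
\item $G$ preserves an integrable complex structure on $S^6$.
\end{enumerate}
In particular, for all positive integers $a,b$ there is a complex structure on $S^6$ with a holomorphic $\C^*$-action that has exactly two fixed points, of weights $\{a,b,-a-b\}$ and $\{-a,-b,a+b\}$.
\end{theorem*}

The results of \cite{Alp,Eng} are used only in Section \ref{sec:sphere}, in the form stated in Theorem \ref{thm:AC}. The first theorem does not depend on them.

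\subsection{Notation, conventions}
A zero of a holomorphic vector field is \emph{simple} if the linear part of the field there is invertible. The eigenvalues of the linear part are called the \emph{weights} at the zero. For the generator of a $\C^*$-action they are the usual integer weights.

An orthogonal representation of $S^1$ is a sum of a trivial representation and of planes on which $s\in S^1$ acts as multiplication by $s^k$, $k\geq0$. These integers $k$ are its \emph{rotation numbers}. The unit sphere of a Euclidean space $E$ is denoted by $S(E)$. A smooth circle action on a six-manifold is \emph{linear} if it is equivariantly diffeomorphic to the action on $S^6$ given by a homomorphism $S^1\to\SO(7)$.

Throughout, $N$ is a lattice of rank two, $M$ is its dual, $N_\R=N\otimes\R$, and $T=N\otimes\C^*$. We write $z^{[n]}\in T$ for the value at $z\in\C^*$ of the cocharacter $n\in N$, and $\chi^m$ for the character $m\in M$. The proper homomorphism $\Log\colon T\to N_\R$ is defined by $\Log(z^{[n]})=-\log|z|\cdot n$, and its kernel is the compact torus $T_c$. If $T$ acts on a complex manifold, every $\xi\in N\otimes\C$ induces a vector field $V_\xi$, normalized so that $V_\xi\chi^m=m(\xi)\chi^m$ on $T$.

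\section{Preliminaries}\label{sec:prelim}

We recall here the restrictions that the weights must satisfy, and the facts on smooth group actions that will be needed.

\subsection{Vector fields with two simple zeros}

The following statement goes back to Kosniowski, \cite{Kos74}. We include a proof, since we want it for arbitrary complex weights.

\begin{proposition}\label{prop:Kos}
Let $V$ be a holomorphic vector field on a compact complex manifold $X$ of dimension $n\geq1$. Assume that $V$ has exactly two zeros, both simple, with weights $w_1,\dots,w_n$ and $w'_1,\dots,w'_n$. Then $w_i'=-w_i$ after renumbering, and either $n=1$, or $n=3$ and $w_1+w_2+w_3=0$.
\end{proposition}

\begin{proof}
For small $s\neq0$ the fixed points of $\exp(sV)$ are the zeros of $V$. By the holomorphic Lefschetz formula, \cite{AB}, the function
$$F(s,y):=\prod_{i}\frac{1+ye^{sw_i}}{1-e^{sw_i}}+\prod_{i}\frac{1+ye^{sw'_i}}{1-e^{sw'_i}}$$
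equals $\sum_{p,q}(-1)^qy^p\tr\big(\exp(sV)^*\,|\,\HH^q(X,\Omega^p_X)\big)$. Its coefficients are therefore finite linear combinations of exponentials in $s$. Let $s\to\infty$ along a general ray $\R_{>0}\theta$. Then $F$ tends to $(-y)^d+(-y)^{d'}$, where $d$ and $d'$ count the weights $w$ with $\re(\theta w)>0$ at the two zeros. A combination of exponentials that is bounded on a general ray is constant, so
\begin{equation}\label{eq:rigid}
F(s,y)=(-y)^d+(-y)^{d'}.
\end{equation}
Replacing $\theta$ with $-\theta$ gives $\{d,d'\}=\{n-d,n-d'\}$.

The weights minimizing $|\re(\theta w)|$ are all of the form $\pm w_0$, with $\re(\theta w_0)<0$. In the expansion of $F$ along the ray, the first correction is a multiple of $e^{sw_0}$. At a zero with index $k\in\{d,d'\}$, a weight $w_0$ contributes $(1+y)(-y)^k$ to it, and a weight $-w_0$ contributes $-(1+y)(-y)^{k-1}$. These contributions must cancel. Hence, up to exchanging the zeros, $d'=d+1$ and $n=2d+1$.

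If $n=1$, the absence of a pole at $s=0$ gives $w_1'=-w_1$. Let $n\geq3$. Setting $y=0$ in (\ref{eq:rigid}) we get
\begin{equation}\label{eq:todd}
\prod_i(1-e^{sw_i})=-\prod_i(1-e^{sw'_i}).
\end{equation}
The zero divisor of $1-e^{sw}$ is $(2\pi i/w)\Z$. Comparing the nonzero roots closest to the origin, and proceeding by induction, we may assume that $w_i'=\pm w_i$ for all $i$. If $w_i'=w_i$ for some $i$, then $1+ye^{sw_i}$ divides $(-y)^d(1-y)$ for general $s$, which is absurd. So $w'_i=-w_i$ for all $i$, and then (\ref{eq:todd}) gives $\sum_iw_i=0$.

Finally put $y=-e^{2z}$ and $c_i=\coth(sw_i/2)$. Equation (\ref{eq:rigid}) becomes
$$\prod_i(\cosh z+c_i\sinh z)+\prod_i(\cosh z-c_i\sinh z)=2\cosh z.$$
The coefficients of $z^2$ give $n+2\sum_{i<j}c_ic_j=1$. The constant term of the Laurent series of $\sum_{i<j}c_ic_j$ at $s=0$ is $\frac13\sum_{i\neq j}w_i/w_j=-n/3$. Thus $n=3$.
\end{proof}

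\subsection{Rotations of the six-sphere}

A circle subgroup $G\subset\SO(7)$ is determined, up to conjugation, by its rotation numbers $0\leq a\leq b\leq c$, which have no common divisor. A maximal torus of $\DG_2$ acts on $\R^7=\C^3\oplus\R$ as the diagonal subgroup of $\SU(3)$. Hence $G$ is conjugate to a subgroup of $\DG_2$ if and only if $c=a+b$.

\begin{lemma}\label{lem:necessary}
If $G$ preserves an almost complex structure on $S^6$, then $c=a+b$.
\end{lemma}

\begin{proof}
If $a>0$ there are two fixed points. The weights of an almost complex circle action on a closed six-manifold with two fixed points are $\pm\{k,l,-k-l\}$, for some $k,l>0$ (\cite{Jan17}, see also \cite[Theorem~2.1]{Jan20}), and the claim follows. If $a=b=0$, then the fixed locus $S^4$ would be almost complex, which is impossible.

It remains to exclude $0=a<b<c$. In this case the fixed locus is an almost complex two-sphere $C$. The two isotypic summands of its normal bundle are complex line bundles, and they are trivial as real bundles. Then $c_1(S^6)$ has degree two on $C$, while $\HH^2(S^6,\Z)=0$.
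\end{proof}

We will use freely the following facts, for which we refer to \cite[Chapters~III and~VI]{Bre}. By Smith theory, the fixed locus of a group of prime order $p$ acting smoothly on a homotopy sphere is a mod $p$ homology sphere. For compact Lie groups, invariant tubular neighborhoods are unique up to equivariant isotopy and orthogonal bundle automorphism, equivariant isotopies of compact invariant submanifolds extend to the ambient manifold, and equivariant homotopies can be smoothed.

\section{Mumford models and their flops}\label{sec:Mumford}

In this section we describe an analytic version of Mumford's construction, \cite{Mum}, paying attention to its dependence on the triangulation.

\subsection{Frames and periods}

\begin{definition}
A \emph{frame} is a triple $\alpha=(\alpha_1,\alpha_2,\alpha_3)$ of elements of $M$ such that $\alpha_1,\alpha_2$ is a basis and $\alpha_1+\alpha_2+\alpha_3=0$.
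\end{definition}

The lines $\{\alpha_i=k\}$, $k\in\Z$, cut $N_\R$ into an $N$-invariant triangulation $\cT_\alpha$ with vertex set $N$. It does not change if we permute the $\alpha_i$ or replace $\alpha$ with $-\alpha$. Its triangles are the translates of
$$\tau=\{\alpha_1\geq0,\ \alpha_2\geq0,\ \alpha_3\geq-1\}$$
and of $-\tau$. The cones over the simplices of $\cT_\alpha\times\{1\}\subset N_\R\oplus\R$ form an infinite fan, which defines a smooth toric threefold $Y_\alpha\supset T\times\C^*$. The second projection extends to a function $t\colon Y_\alpha\to\C$. Every triangle gives a chart $\C^3$ in which $t=z_1z_2z_3$; for $\pm\tau$ the coordinates are
\begin{equation}\label{eq:chart}
z_1=\chi^{\pm\alpha_1},\qquad z_2=\chi^{\pm\alpha_2},\qquad z_3=t\chi^{\pm\alpha_3}.
\end{equation}

\begin{remark}\label{rem:frames}
Let $\xi\in N$ be primitive and let $a,b$ be coprime integers. Since ${\rm GL}_2(\Z)$ is transitive on the primitive vectors of $\Z^2$, there is a frame with $\alpha(\xi)=(a,b,-a-b)$.
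\end{remark}

\begin{definition}\label{def:periods}
Let $\Delta\subset\C$ be a disc centered at $0$, and $\Delta^*=\Delta\setminus\{0\}$. A \emph{system of periods} is a homomorphism $\lambda\mapsto\pi_\lambda$ from $N$ to the group of holomorphic maps $\Delta^*\to T$, of the form
$$\pi_\lambda(t)=t^{[\lambda]}c_\lambda(t),$$
with $c_\lambda\colon\Delta\to T$ holomorphic.
\end{definition}

Given a system of periods, $N$ acts on $T\times\Delta^*$ by $\lambda\cdot(x,t)=(x\pi_\lambda(t),t)$. This map is the composition of the fiberwise action of $c_\lambda(t)$ with the toric automorphism induced by the shear $(n,k)\mapsto(n+k\lambda,k)$, which preserves the fan. So the action extends to $t^{-1}(\Delta)\subset Y_\alpha$, and it commutes with $T$.

\begin{lemma}\label{lem:proper}
After shrinking $\Delta$, the following holds for every frame $\alpha$. The action of $N$ on $t^{-1}(\Delta)$ is free and properly discontinuous, and the quotient is proper over $\Delta$.
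\end{lemma}

\begin{proof}
Assume that $\Delta$ has radius less than one, and define $\phi\colon T\times\Delta^*\to N_\R$ by $\phi(x,t)=-\Log(x)/\log|t|$. In the chart of a triangle, the numbers $\log|z_i|/\log|t|$ are the barycentric coordinates of $\phi$ with respect to that triangle.

Let $D\subset\Delta$ be a closed disc centered at $0$. We claim that a subset of $T\times(D\setminus\{0\})$ is relatively compact in $Y_\alpha$ if and only if $\phi$ is bounded on it. Indeed, a bounded subset of $N_\R$ meets finitely many triangles, and the preimage of a triangle lies in the closed unit polydisc of its chart. Conversely, on a bounded subset of a chart the barycentric coordinates are bounded from below and have sum one, so they are bounded.

We have $\phi(\lambda\cdot(x,t))=\phi(x,t)+L_t(\lambda)$, where $L_t$ is a linear endomorphism of $N_\R$ that tends to the identity as $t\to0$. Shrink $\Delta$ so that $\|L_t-{\rm id}\|\leq1/2$ for all $t\in\Delta^*$. Let $U\subset t^{-1}(\Delta)$ be open and relatively compact. If $\lambda U\cap U\neq\emptyset$, then this intersection meets $T\times\Delta^*$, and the claim bounds $\lambda$. So the action is properly discontinuous, and it is free because $N$ has no torsion. Finally, every point of $T\times(D\setminus\{0\})$ can be moved by $N$ into a fixed set on which $\phi$ is bounded. The closure $K$ of this set is compact. Then $N\cdot K$ is closed and dense in $t^{-1}(D)$, hence equal to it.
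\end{proof}

\begin{definition}
The complex threefold $W_\alpha:=t^{-1}(\Delta)/N$, with its $T$-action and its map to $\Delta$, is the \emph{Mumford model} associated to the system of periods and to the frame $\alpha$.
\end{definition}

Its fiber over $t\neq0$ is the compact torus $T/\{\pi_\lambda(t):\lambda\in N\}$.

\begin{lemma}\label{lem:orbits}
The $T$-action on $W_\alpha$ has exactly two fixed points $p_\pm$, with weights $\pm\{\alpha_1,\alpha_2,\alpha_3\}$. They are joined by three smooth invariant rational curves $C_1,C_2,C_3$, otherwise disjoint, and $T$ acts on $C_i$ through $\chi^{\alpha_i}$. Moreover:
\begin{enumerate}
\item the complement of these curves in the central fiber is a free orbit;
\item the $T$-manifold $W_\alpha\setminus(C_1\cup C_2\cup C_3)$ does not depend on $\alpha$;
\item if $\alpha_i(\xi)\neq0$ for all $i$, then the only zeros of $V_\xi$ are $p_\pm$.
\end{enumerate}
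\end{lemma}

\begin{proof}
The $T$-orbits in $t^{-1}(0)$ correspond to the simplices of $\cT_\alpha$. The group $N$ permutes these simplices freely, with one orbit of vertices, three of edges and two of triangles. Every edge separates a translate of $\tau$ from a translate of $-\tau$, so the corresponding $\P^1$ embeds in the quotient. The weights are read from (\ref{eq:chart}). This proves the first part and (1). The open set in (2) is the quotient of the open set defined by the rays of the fan, and the rays do not depend on $\alpha$. All stabilizers on this set are discrete, which gives (3).
\end{proof}

\subsection{Atiyah flops}\label{ssec:flops}

Let $E$ be an oriented Euclidean space of dimension four, and let
$$Q=\{u+iv\in E\otimes\C:\ |u|=|v|,\ u\perp v\}$$
be the quadric cone of isotropic vectors. Write $\mathfrak{so}(E)=\Lambda^+\oplus\Lambda^-$ for the decomposition into self-dual and anti-self-dual parts. We normalize the metric so that the elements of $S(\Lambda^\pm)$ are the orthogonal complex structures on $E$. The two families of planes contained in $Q$ are $\{u+iJu:u\in E\}$, with $J\in S(\Lambda^\pm)$. Hence the two small resolutions $Q^\pm\to Q$ are, as smooth $\SO(E)$-manifolds,
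\begin{equation}\label{eq:small}
Q^\pm=E\times S(\Lambda^\pm)\longrightarrow Q,\qquad(u,J)\longmapsto u+iJu.
\end{equation}
Their exceptional curves are $C^\pm=\{0\}\times S(\Lambda^\pm)$. The map $Q^+\dashrightarrow Q^-$ is the flop of \cite{Ati}.

\begin{definition}\label{def:flop}
Let a compact torus act on $E$ and on two smooth six-manifolds $X^\pm$. We say that $X^+$ and $X^-$ are \emph{related by an Atiyah flop modeled on $E$} if there exist:
\begin{enumerate}
\item an invariant neighborhood $U$ of $0\in Q$, and equivariant open embeddings of its preimages $U^\pm\subset Q^\pm$ into $X^\pm$;
\item an equivariant diffeomorphism $X^+\setminus C^+\to X^-\setminus C^-$ which restricts to the identity of $U\setminus\{0\}$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:mutation}
Let $\alpha$ be a frame and let $\alpha'=(\alpha_1,-\alpha_2,\alpha_2-\alpha_1)$. Let $E$ be the real representation of $T_c$ underlying $\chi^{\alpha_1}\oplus\chi^{\alpha_2}$. For a suitable orientation of $E$, the identification of Lemma \ref{lem:orbits} {\rm(2)} extends to an Atiyah flop modeled on $E$ between $X^+=W_{\alpha'}$ and $X^-=W_\alpha$. In both models the exceptional curve is $C_3$.
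\end{lemma}

\begin{proof}
The triangulations $\cT_\alpha$ and $\cT_{\alpha'}$ refine the tiling by translates of the parallelogram $\{0\leq\alpha_1,\alpha_2\leq1\}$, and they use its two different diagonals. In both models the complement of $C_3$ corresponds to the vertices and the edges of this tiling, so the two complements coincide. The affine toric variety of the cone over the parallelogram is embedded in $\C^4$ by
$$\chi^{\alpha_1},\quad t\chi^{-\alpha_1},\quad\chi^{\alpha_2},\quad-t\chi^{-\alpha_2},$$
with equation $y_1y_2+y_3y_4=0$. It is $T_c$-equivariantly isomorphic to $Q$, and the two diagonals give its two small resolutions. On each side the exceptional curve is disjoint from its nontrivial $N$-translates. By Lemma \ref{lem:proper}, a small neighborhood of it embeds in the quotient.
\end{proof}

\section{Two fixed points: torus fibrations over an elliptic curve}\label{sec:elliptic}

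We now embed Mumford models in compact threefolds, keeping the action of the whole torus $T$. To this end we need a family of discrete cocompact subgroups of $T$ over a compact curve, which degenerates only as in Definition \ref{def:periods}.

\subsection{The periods}

Let $\zeta=e^{\pi i/3}$, so that $\zeta^2=\zeta-1$, and take $N=\Z[\zeta]\subset N_\R=\C$. Multiplication by $\lambda\in N$ induces an endomorphism $x\mapsto x^\lambda$ of $T$, such that
$$(z^{[n]})^\lambda=z^{[\lambda n]},\qquad\Log(x^\lambda)=\lambda\Log(x).$$
Fix a real number $0<\rho\leq1/16$. For $z\in\C^*\setminus\rho^\Z$ we set
$$P(z):=\prod_{k\geq0}(1-\rho^kz^{-1})^{[\zeta^k]}\prod_{k\geq1}(1-\rho^kz)^{[\zeta^{-k}]},\qquad q(z):=\rho^{[1]}(-z)^{[\zeta]}P(z).$$
The exponents take only six values, so the products converge locally uniformly and define holomorphic maps to $T$.

\begin{lemma}\label{lem:q}
The map $q$ has the following properties:
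\begin{enumerate}
\item $q(\rho z)=q(z)^\zeta$;
\item $\Log q(z)\neq0$ for every $z\in\C^*\setminus\rho^\Z$;
\item in the coordinate $t=1-z^{-1}$ near $z=1$ we have $q=t^{[1]}c(t)$, where $c$ is a holomorphic map from a disc to $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Shifting the indices in the two products we find
$$P(\rho z)=P(z)^\zeta\left(\frac{1-\rho^{-1}z^{-1}}{1-\rho z}\right)^{[1]}=P(z)^\zeta(-\rho z)^{[-1]}.$$
Therefore $q(\rho z)=\rho^{[\zeta]}(-z)^{[\zeta-1]}P(z)^\zeta=q(z)^\zeta$, which is (1).

By (1), it suffices to prove (2) for $\rho^{1/2}\leq|z|\leq\rho^{-1/2}$. The factors $\rho^{[1]}$, $(-z)^{[\zeta]}$ and $(1-z^{-1})^{[1]}$ contribute to $\re\Log q(z)$ the amount
$$-\log\rho-\log\frac{|z-1|}{|z|^{1/2}}\ \geq\ -\log\rho-\log(2\rho^{-1/4})\ \geq\ 2\log2.$$
For $k\geq1$ we have $|\rho^kz^{\pm1}|\leq\rho^{k-1/2}\leq1/4$. Since $\big|\log|1-u|\big|\leq2|u|$ when $|u|\leq1/2$, the remaining factors contribute at most
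$$4\sum_{k\geq1}\rho^{k-1/2}\leq\frac{16}{15}<2\log2$$
in absolute value. Hence $\re\Log q(z)>0$.

Property (3) holds because $1-z^{-1}$ is the only factor that vanishes at $z=1$.
\end{proof}

\subsection{The threefolds}

\begin{theorem}\label{thm:torus}
Let $\alpha^1,\dots,\alpha^d$ be frames, $d\geq1$. There exists a compact connected complex threefold $X$ with trivial canonical bundle and an effective holomorphic $T$-action with exactly $2d$ fixed points, whose weights are $\pm\alpha^1,\dots,\pm\alpha^d$. If $\alpha^j_i(\xi)\neq0$ for all $i,j$, then these points are the only zeros of $V_\xi$.
\end{theorem}

\begin{proof}
For $z\in\C^*\setminus\rho^\Z$ let $\Gamma_z=\{q(z)^\lambda:\lambda\in N\}\subset T$. Since $\zeta N=N$, Lemma \ref{lem:q} (1) gives $\Gamma_{\rho z}=\Gamma_z$. Let $B=\C^*/\rho^{d\Z}$, let $o_j\in B$ be the class of $\rho^j$, and put $B^\circ=B\setminus\{o_1,\dots,o_d\}$. Then $\Gamma_b$ is well defined for $b\in B^\circ$. Let $X^\circ$ be the quotient of $T\times B^\circ$ by the relation $(x,b)\sim(x\gamma,b)$, $\gamma\in\Gamma_b$.

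Over a small open subset of $B^\circ$, lifted to $\C^*$, this relation is given by the action $\lambda\cdot(x,z)=(xq(z)^\lambda,z)$ of $N$. By Lemma \ref{lem:q} (2) the map
$$(x,z)\longmapsto\left(\frac{\Log x}{\Log q(z)},\,z\right)$$
is defined and proper, and it transforms this action into the action of $N$ on $\C$ by translations. So $X^\circ\to B^\circ$ is a proper holomorphic submersion, with fibers $T/\Gamma_b$.

Near $o_j$ we use the coordinate $t=1-\rho^jz^{-1}$. By Lemma \ref{lem:q} (3), the maps $\pi_\lambda=q(\rho^{-j}z)^\lambda=t^{[\lambda]}c(t)^\lambda$ form a system of periods. Over a punctured disc its Mumford models coincide with $X^\circ$, so we may glue in $W_{\alpha^j}$. The resulting threefold $X$ is connected and proper over $B$, and $T$ acts on it by translations. The stabilizers on $X^\circ$ are discrete. The assertions on effectiveness, fixed points and zeros now follow from Lemma \ref{lem:orbits}.

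Let $m_1,m_2$ be a basis of $M$. The form $d\log\chi^{m_1}\wedge d\log\chi^{m_2}\wedge d\log z$ is invariant under $(x,z)\mapsto(xq(z)^\lambda,z)$ and under $z\mapsto\rho z$, so it descends to $X^\circ$. In the charts of a Mumford model we have
$$d\log\chi^{m_1}\wedge d\log\chi^{m_2}\wedge dt=\pm dz_1\wedge dz_2\wedge dz_3.$$
Hence the form extends to $X$ without zeros.
\end{proof}

\begin{theorem}\label{thm:twozeros}
Two multisets of $n\geq1$ nonzero complex numbers are the weights of a holomorphic vector field with exactly two zeros on a compact complex $n$-fold if and only if they are opposite to each other and either $n=1$, or $n=3$ and their sums are zero.
\end{theorem}

\begin{proof}
The condition is necessary by Proposition \ref{prop:Kos}. For $n=1$ take $\P^1$. For $n=3$ apply Theorem \ref{thm:torus} with $d=1$, and choose $\xi\in N\otimes\C$ such that $\alpha^1(\xi)$ is the first multiset.
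\end{proof}

\begin{remark}
If the weights are integers then $\xi\in N$, and $V_\xi$ generates a $\C^*$-action. The manifolds $X$ and $X\times X$ show that the lower bound $\lfloor n/2\rfloor+1$ for the number of fixed points, suggested in \cite{Kos80}, is attained by holomorphic actions when $n=3$ and $n=6$.
\end{remark}

\subsection{More fixed points}

\begin{theorem}\label{thm:CY}
Let $A$ be a closed connected almost complex six-manifold with $c_1(A)=0$ in $\HH^2(A,\Q)$. Assume that $S^1$ acts on $A$, preserving the almost complex structure, with finite and nonempty fixed locus. Then there is a holomorphic $\C^*$-action on a compact connected complex threefold with trivial canonical bundle, having the same number of fixed points and the same weights.
\end{theorem}

\begin{proof}
We may assume that the action is effective. The equivariant first Chern class comes from $\HH^2(BS^1,\Q)$, so the sum of the weights is the same at all fixed points. This sum is zero, because every integer occurs as a weight as often as its opposite, \cite{Hat}. Hence the weights at each point are $\pm\{a,b,-a-b\}$, with $a,b$ positive and coprime.

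We claim that $\{a,b,-a-b\}$ and $\{-a,-b,a+b\}$ occur equally often, and we argue by descending induction on $m=a+b\geq2$. At a point with a weight $\pm m$ the other two weights are prime to $m$. The component through this point of the fixed locus of $\Z/m$ is therefore a two-sphere. It contains exactly one other fixed point, with a weight $\mp m$, and the other weights there have the same residues modulo $m$. So, among the points whose other two weights have residues $\{a,-a\}$, there are as many with a weight $m$ as with a weight $-m$. By induction, the points having a weight of absolute value greater than $m$ contribute equally to the two counts. The remaining points have weights $\{-a,-b,m\}$ in the first count and $\{a,b,-m\}$ in the second. This proves the claim.

Thus the weights are $\pm\{a_j,b_j,-a_j-b_j\}$, $j=1,\dots,d$. Fix a primitive $\xi\in N$, choose frames with $\alpha^j(\xi)=(a_j,b_j,-a_j-b_j)$ by Remark \ref{rem:frames}, and restrict the action of Theorem \ref{thm:torus} to the cocharacter $\xi$.
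\end{proof}

\begin{corollary}\label{cor:four}
The weights of an almost complex circle action with four fixed points on a closed six-manifold of Todd genus zero are those of a holomorphic $\C^*$-action on a compact complex threefold.
\end{corollary}

\begin{proof}
By \cite[Theorem~1.2]{Jan20}, up to reversing the action there are three possibilities, with $a,b,c,d$ positive integers:
\begin{enumerate}
\item $\pm\{a,b,-a-b\}$ and $\pm\{c,d,-c-d\}$;
\item $\{a,b,-3a-b\}$, $\{a+b,-b,-3a-2b\}$, $\{-2a-b,3a+b,3a+2b\}$ and $\{-a,-a-b,2a+b\}$;
\item $\pm\{b,a,-2a-b\}$ and $\pm\{b,-a-b,2a+b\}$.
\end{enumerate}
The first is realized by a disjoint union of two actions with two fixed points. For the others we use the blowups proposed in \cite[Section~2]{Jan20}. Take $X$ as in Theorem \ref{thm:torus}, with $d=1$. If $\alpha(\xi)=(a,a+b,-2a-b)$, blowing up $p_+$ gives (2). If $\alpha(\xi)=(a,b,-a-b)$, blowing up $C_2$ gives (3).
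\end{proof}

\section{Atiyah flops and linear actions}\label{sec:linear}

In this section all manifolds and maps are smooth, and we keep the notation of Section \ref{ssec:flops}. We start with a flop between two linear spheres. It rests on the classical fact that $Q\setminus\{0\}$ is the complement of the zero section in the tangent bundle of $S^3$ (see for instance \cite{STY}).

\subsection{The linear model}

Let
$$\Sigma^\pm:=\big((E\oplus\Lambda^\pm)\setminus\{0\}\big)/\R_{>0}.$$
These are six-spheres with linear actions of $\SO(E)$. By (\ref{eq:small}), $\Sigma^\pm$ contains $Q^\pm$ as the open set of classes $[u:J]$ with $|J|=1$.

\begin{lemma}\label{lem:model}
The identity of $Q\setminus\{0\}$ extends to an $\SO(E)$-equivariant diffeomorphism $\Sigma^+\setminus C^+\to\Sigma^-\setminus C^-$.
\end{lemma}

\begin{proof}
A point of $\Sigma^\pm\setminus C^\pm$ is uniquely written as $[e:A]$, with $e\in S(E)$ and $A\in\Lambda^\pm$. The map $A\mapsto Ae$ is an isomorphism from $\Lambda^\pm$ to $e^\perp$. So $[e:A]\mapsto(e,Ae)$ is an equivariant diffeomorphism onto the tangent bundle of $S(E)$. For both signs it sends $u+iv\in Q\setminus\{0\}$ to $(u/|u|,v/|u|^2)$.
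\end{proof}

For the rest of the section $S^1$ acts on $E$ with coprime rotation numbers $1\leq a\leq b$. We orient $E$ so that the rotation number on $\Lambda^+$ is $w:=b-a$, and the one on $\Lambda^-$ is $a+b$.

\begin{lemma}\label{lem:unique}
Let $j$ be an equivariant open embedding into $\Sigma^+$ of an invariant neighborhood of $C^+\subset\Sigma^+$. Then $j$ agrees near $C^+$ with an equivariant diffeomorphism of $\Sigma^+$.
\end{lemma}

\begin{proof}
Write $C=C^+$ and $\Sigma=\Sigma^+$. We are free to compose $j$ with equivariant diffeomorphisms of $\Sigma$, and thus to deform it near $C$ by equivariant isotopies. We will make it the identity in three steps.

\smallskip
\noindent\emph{Step 1: we may assume that $j(C)=C$.} If $w=0$, then $C$ is the fixed locus of $S^1$. If $w\geq2$, then $C$ is the fixed locus of $\Z/w$, since $w$ is prime to $a$ and $b$. In both cases $j(C)=C$.

Let $w=1$. Then $\Sigma=S(V\oplus\R)$, where $V$ has rotation numbers $1,a,a+1$. The invariant sphere $j(C)$ passes through the two poles, and the action is free on the rest of it. Near each pole there is an equivariant chart in which $j(C)$ is a plane. After an isotopy we may therefore assume that, near each pole, $j(C)$ is the cone over an orbit in $S(V_1)$, where $V_1\subset V$ is the summand with rotation number one. The group $\UU(V_1)$ is transitive on these orbits. Applying a diffeomorphism $(v,h)\mapsto(g_hv,h)$, where $g_h$ is a path in $\UU(V_1)$ that is constant near $h=\pm1$, we get $j(C)=C$ near both poles.

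The free locus of $\Sigma$ is the complement of at most two two-spheres, so it is simply connected. Its quotient is a simply connected five-manifold, in which $C$ and $j(C)$ define properly embedded arcs that agree outside a compact set. These arcs are homotopic relative to their ends. By general position they are related by an ambient isotopy with compact support. We lift this isotopy by means of a connection, and extend it to $\Sigma$ by the identity.

\smallskip
\noindent\emph{Step 2: we may assume that $j$ is the identity on $C$.} Equivariant isometries of $C$ extend to $\Sigma$, so it is enough to see that $j_{|C}$ is equivariantly isotopic to an isometry. For $w=0$ this follows from \cite{Sma59}. For $w\geq1$, after a reflection in the equator and an isotopy, $j_{|C}$ is the identity near the poles. In cylindrical coordinates it is then of the form $(\theta,h)\mapsto(\theta+f(h),g(h))$, with $g$ increasing. Linear interpolation deforms it to the identity.

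\smallskip
\noindent\emph{Step 3: the normal direction.} By the uniqueness of tubular neighborhoods we may assume that $j(u,J)=(R(J)u,J)$ near $C$, where $R\colon C\to\OO(E)$ satisfies $R(s\cdot J)=sR(J)s^{-1}$ for $s\in S^1$. It suffices to deform $R$, through maps with this property, to the constant map with value ${\rm id}_E$.

If $w=0$, then $a=b=1$ and $R$ takes values in the centralizer $\UU(2)$ of the circle. This group is connected and $\pi_2(\UU(2))=0$, so we are done. If $w\geq1$, then $a\neq b$, and the centralizer of the circle in $\OO(E)$ is a maximal torus $K$. Restriction to a meridian identifies the continuous equivariant maps $R$ with the paths in the centralizer of $\Z/w$ that have both ends in $K$. Such a path lies in the identity component $L$ of that centralizer. Since $K$ is a maximal torus of $L$, the quotient $L/K$ is simply connected. Hence the path can be deformed, with its ends in $K$, to the constant path at the identity.
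\end{proof}

\begin{proposition}\label{prop:flop}
Let $X^+$ and $X^-$ be circle manifolds related by an Atiyah flop modeled on $E$. If the action on $X^+$ is linear, then so is the action on $X^-$.
\end{proposition}

\begin{proof}
A linear action with a fixed point is determined by the tangent representation at that point. The curve $C^+$ contains a fixed point, and it has the same neighborhood in $X^+$ and in $\Sigma^+$. So there is an equivariant diffeomorphism $X^+\to\Sigma^+$, and by Lemma \ref{lem:unique} we may choose it to be the identity near $C^+$. Using Lemma \ref{lem:model} we obtain an equivariant diffeomorphism
$$X^-\setminus C^-\simeq X^+\setminus C^+\simeq\Sigma^+\setminus C^+\simeq\Sigma^-\setminus C^-,$$
which is the identity on a punctured neighborhood of $C^-$. It extends to an equivariant diffeomorphism $X^-\to\Sigma^-$.
\end{proof}

\subsection{Actions with a fixed two-sphere}

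We also need a starting point for the flops. The next argument is an instance of the known correspondence between semifree circle actions and knots of codimension three, see \cite{Lev}.

\begin{lemma}\label{lem:base}
Let $S^1$ act on a homotopy six-sphere $X$. Assume that $X$ contains a two-sphere $C$ with an invariant neighborhood $C\times\C^2$, on which $S^1$ acts by scalar multiplication on the second factor. Then the action is linear.
\end{lemma}

\begin{proof}
For every prime $p$ the fixed locus of $\Z/p$ is a mod $p$ homology sphere having $C$ as a component, so it equals $C$. Hence the action on $X\setminus C$ is free. The Hopf map $\C^2\to\R^3$ makes $O:=X/S^1$ a smooth closed five-manifold, in which $C$ has a neighborhood $C\times\R^3$.

The manifold $X\setminus C$ is $2$-connected. So $O\setminus C$ is simply connected, and $\pi_2(O\setminus C)\simeq\Z$ is generated by a sphere linking $C$. This group surjects onto $\pi_2(O)$, where the linking sphere is trivial. Therefore $O$ is a homotopy sphere, and it is diffeomorphic to $S^5$ by \cite{KM,Sma62}.

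The linear sphere $X'=S(\C^2\oplus\R^3)$ satisfies the same hypotheses; let $O'$ be its orbit space. Any two embeddings of $S^2$ in $S^5$ are isotopic, \cite{Hae}, and $\pi_2(\SO(3))=0$. Orienting $O$ and $O'$ compatibly with $C\times\R^3$, we thus find a diffeomorphism $O\to O'$ that is the identity near $C$. The two circle bundles over $O\setminus C$ have the same Euler class, since they agree on the linking sphere. So they are isomorphic. Near $C$ an isomorphism differs from the identity by a map $C\times(\R^3\setminus\{0\})\to S^1$. This map has a logarithm, because its domain is simply connected. Cutting off the logarithm, we make the isomorphism equal to the identity near $C$. It then extends to an equivariant diffeomorphism $X\to X'$.
\end{proof}

\section{Two fixed points: the case of the six-sphere}\label{sec:sphere}

We will use the following properties of the Alp\"oge--Claude threefold. For the construction and the Mumford model we refer to \cite{Alp} and \cite[Section~2]{Eng}; for the automorphism group, to \cite[Proposition~9.23]{Alp}, which is recalled in \cite{LLZ}.

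\begin{theorem}[\cite{Alp,Eng}]\label{thm:AC}
There exist a complex threefold $Z$ diffeomorphic to $S^6$ and a holomorphic map $f\colon Z\to\P^1$ such that:
\begin{enumerate}
\item the preimage of some disc $\Delta\subset\P^1$ is isomorphic over $\Delta$ to a Mumford model $W_\beta$;
\item $\Aut^0(Z)\simeq\C^*$, and this group preserves every fiber of $f$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:cochar}
The $\C^*$-action on $W_\beta\subset Z$ is the restriction of the $T$-action to a primitive cocharacter $\xi\in N$.
\end{lemma}

\begin{proof}
The generator of the action is tangent to the fibers over $\Delta^*$, which are compact quotients of $T$. So it is of the form $V_{\xi(t)}$, for a holomorphic map $\xi\colon\Delta^*\to N\otimes\C$. Its flow is trivial at time $2\pi i$, hence $\exp(2\pi i\,\xi(t))=\pi_\lambda(t)$ for some $\lambda\in N$, which is independent of $t$ by continuity. When $t$ turns around the origin, the left hand side describes a contractible loop in $T$, and the right hand side describes a loop of class $\lambda\in N=\pi_1(T)$. So $\lambda=0$, and $\xi(t)$ is a constant element of $N$. It is primitive because the action on the connected manifold $Z$ is effective.
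\end{proof}

For any frame $\alpha$, let $Z_\alpha$ be obtained from $Z$ by replacing $W_\beta$ with the model $W_\alpha$ of the same system of periods. The two models agree over $\Delta^*$, so $Z_\alpha$ is a compact complex threefold. By Lemma \ref{lem:cochar} it inherits a holomorphic $\C^*$-action, whose weights at $p_\pm$ are $\pm\alpha(\xi)$.

\begin{proposition}\label{prop:Zalpha}
For every frame $\alpha$, the action of $S^1\subset\C^*$ on $Z_\alpha$ is linear, with rotation numbers $|\alpha_1(\xi)|,|\alpha_2(\xi)|,|\alpha_3(\xi)|$. In particular $Z_\alpha$ is diffeomorphic to $S^6$.
\end{proposition}

\begin{proof}
We first check that $Z_\alpha$ is a homotopy sphere. By Lemma \ref{lem:orbits}, $Z$ and $Z_\alpha$ have a common open subset, whose complement in each of them is a union of three two-spheres through two points. These complements have real codimension four, so removing them does not change $\pi_1$ and $\pi_2$. Hence $Z_\alpha$ is $2$-connected. By additivity of the compactly supported Euler characteristic, $\chi(Z_\alpha)=\chi(Z)=2$. Poincar\'e duality now shows that $\HH_3(Z_\alpha,\Z)$ is free of rank zero, and the claim follows.

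We prove linearity by induction on $\max_i|\alpha_i(\xi)|$. After permuting the frame and changing its sign, we may assume that
$$\alpha(\xi)=(a,b,-a-b),\qquad0\leq a\leq b.$$
The integers $a,b$ are coprime because $\xi$ is primitive.

If $a=0$, then $b=1$ and the curve $C_1$ is fixed pointwise. By Lemma \ref{lem:mutation}, applied to the frame $(\alpha_2,\alpha_3,\alpha_1)$, and by (\ref{eq:small}), it has an invariant neighborhood $C_1\times E$, where $E$ has rotation numbers $1,1$. So the action is linear by Lemma \ref{lem:base}.

If $a\geq1$, let $\alpha'=(\alpha_1,-\alpha_2,\alpha_2-\alpha_1)$. Then $\alpha'(\xi)=(a,-b,b-a)$, and the action on $Z_{\alpha'}$ is linear by induction. By Lemma \ref{lem:mutation}, $X^+=Z_{\alpha'}$ and $X^-=Z_\alpha$ are related by an Atiyah flop modeled on a representation with rotation numbers $a,b$, and the rotation number of $C^+$ is $b-a$. We conclude by Proposition \ref{prop:flop}.

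The rotation numbers are those of the tangent representation at $p_+$.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm:main}
For a circle subgroup $G\subset\SO(7)$ the following are equivalent:
\begin{enumerate}
\item $G$ preserves an almost complex structure on $S^6$;
\item $G$ is conjugate to a subgroup of $\DG_2$;
\item $G$ preserves an integrable complex structure on $S^6$.
\end{enumerate}
Moreover, for all positive integers $a,b$ there is a complex structure on $S^6$ with a holomorphic $\C^*$-action that has exactly two fixed points, of weights $\pm\{a,b,-a-b\}$.
\end{theorem}

\begin{proof}
Clearly (3) implies (1), and (1) implies (2) by Lemma \ref{lem:necessary}. Assume (2), so that $G$ has rotation numbers $a,b,a+b$, with $a,b$ coprime. By Remark \ref{rem:frames} there is a frame with $\alpha(\xi)=(a,b,-a-b)$. By Proposition \ref{prop:Zalpha}, there is a diffeomorphism $Z_\alpha\to S^6$ that transforms $S^1$ into $G$. Transporting the complex structure we get (3).

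If $a,b>0$, then $G$ has two fixed points, so $p_\pm$ are the only fixed points of $\C^*$ on $Z_\alpha$. Their weights are $\pm\{a,b,-a-b\}$. This proves the last assertion for coprime $a,b$. The general case follows by composing the action with a power map of $\C^*$.
\end{proof}

\begin{corollary}
Every element of finite order of $\DG_2$ acts holomorphically on $S^6$ for some complex structure.
\end{corollary}

\begin{proof}
Such an element lies in a circle subgroup of a maximal torus of $\DG_2$.
\end{proof}

\begin{corollary}
There are infinitely many pairwise non-biholomorphic complex structures on $S^6$ that are isomorphic in codimension one to $Z$.
\end{corollary}

\begin{proof}
Each $Z_\alpha$ is isomorphic to $Z$ outside three curves. By Hartogs' theorem the two threefolds have the same holomorphic vector fields, so $\Aut^0(Z_\alpha)\simeq\C^*$. This group has a unique circle subgroup. Its rotation numbers are therefore biholomorphic invariants of $Z_\alpha$, and they take infinitely many values.
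\end{proof}

\begin{thebibliography}{99}

\bibitem{Alp}
Levent Alp\"oge.
\newblock A compact complex threefold fibred by tori over the projective line, and the six-sphere.
\newblock Manuscript, \url{https://alpo.ge/s6.pdf}, 2026.

\bibitem{Ati}
Michael~F. Atiyah.
\newblock On analytic surfaces with double points.
\newblock {\em Proc. Roy. Soc. London Ser. A}, 247:237--244, 1958.

\bibitem{AB}
Michael~F. Atiyah and Raoul Bott.
\newblock A Lefschetz fixed point formula for elliptic complexes. II. Applications.
\newblock {\em Ann. of Math. (2)}, 88:451--491, 1968.

\bibitem{Bre}
Glen~E. Bredon.
\newblock {\em Introduction to compact transformation groups}.
\newblock Academic Press, New York, 1972.

\bibitem{Eng}
Philip Engel.
\newblock Complex structures on $S^6$.
\newblock Preprint, arXiv:2609.38442, 2026.

\bibitem{Fra}
Theodore Frankel.
\newblock Fixed points and torsion on K\"ahler manifolds.
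\newblock {\em Ann. of Math. (2)}, 70:1--8, 1959.

\bibitem{Hae}
Andr\'e Haefliger.
\newblock Plongements diff\'erentiables de vari\'et\'es dans vari\'et\'es.
\newblock {\em Comment. Math. Helv.}, 36:47--82, 1961.

\bibitem{Hat}
Akio Hattori.
\newblock $S^1$-actions on unitary manifolds and quasi-ample line bundles.
\newblock {\em J. Fac. Sci. Univ. Tokyo Sect. IA Math.}, 31:433--486, 1985.

\bibitem{HKP}
Alan~T. Huckleberry, Stefan Kebekus, and Thomas Peternell.
\newblock Group actions on $S^6$ and complex structures on $\mathbb{P}_3$.
\newblock {\em Duke Math. J.}, 102:101--124, 2000.

\bibitem{Jan17}
Donghoon Jang.
\newblock Circle actions on almost complex manifolds with isolated fixed points.
\newblock {\em J. Geom. Phys.}, 119:187--192, 2017.

\bibitem{Jan20}
Donghoon Jang.
\newblock Circle actions on almost complex manifolds with 4 fixed points.
\newblock {\em Math. Z.}, 294:287--319, 2020. Cited after arXiv:1701.08238.

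\bibitem{KM}
Michel~A. Kervaire and John~W. Milnor.
\newblock Groups of homotopy spheres. I.
\newblock {\em Ann. of Math. (2)}, 77:504--537, 1963.

\bibitem{Kos74}
Czes Kosniowski.
\newblock Holomorphic vector fields with simple isolated zeros.
\newblock {\em Math. Ann.}, 208:171--173, 1974.

\bibitem{Kos80}
Czes Kosniowski.
\newblock Some formulae and conjectures associated with circle actions.
\newblock In {\em Topology Symposium, Siegen 1979}, volume 788 of {\em Lecture Notes in Math.}, pages 331--339. Springer, Berlin, 1980.

\bibitem{Kus}
Andrei Kustarev.
\newblock Almost complex circle actions with few fixed points.
\newblock Preprint, arXiv:1303.2351, 2013.

\bibitem{Lev}
Jerome Levine.
\newblock Semi-free circle actions on spheres.
\newblock {\em Invent. Math.}, 22:161--186, 1973.

\bibitem{LLZ}
Ruiming Liang, Chenhan Liu, and Yang Zhang.
\newblock Remarks on the complex structures on $\mathbb{P}^3$ and $S^2\times S^4$.
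\newblock Preprint, arXiv:2608.29651, 2026.

\bibitem{LR}
Wenfei Liu and S\"onke Rollenske.
\newblock Yet another family of complex structures on $S^6$.
\newblock Preprint, arXiv:2609.33826, 2026.

\bibitem{Mum}
David Mumford.
\newblock An analytic construction of degenerating abelian varieties over complete rings.
\newblock {\em Compositio Math.}, 24:239--272, 1972.

\bibitem{PT}
\'Alvaro Pelayo and Susan Tolman.
\newblock Fixed points of symplectic periodic flows.
\newblock {\em Ergodic Theory Dynam. Systems}, 31:1237--1247, 2011.

\bibitem{Sma59}
Stephen Smale.
\newblock Diffeomorphisms of the $2$-sphere.
\newblock {\em Proc. Amer. Math. Soc.}, 10:621--626, 1959.

\bibitem{Sma62}
Stephen Smale.
\newblock On the structure of manifolds.
\newblock {\em Amer. J. Math.}, 84:387--399, 1962.

\bibitem{STY}
Ivan Smith, Richard~P. Thomas, and Shing-Tung Yau.
\newblock Symplectic conifold transitions.
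\newblock {\em J. Differential Geom.}, 62:209--242, 2002.

\bibitem{Via1}
Jeff Viaclovsky.
\newblock A two-parameter family of complex structures on $S^6$.
\newblock Preprint, arXiv:2609.33785, 2026.

\bibitem{Via2}
Jeff Viaclovsky.
\newblock K3 surfaces and the six-sphere.
\newblock Preprint, arXiv:2612.35660, 2026.

\end{thebibliography}

\end{document}
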